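\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Log-concave Maximum Likelihood for Multivariate Time Series:\\ Asymptotic Normality in Every Dimension,\\ With or Without Log-concave Innovations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We derive the limit distribution of the log-concave maximum likelihood estimator of the parameters of a multivariate time series model, such as vector ARMA or vector ARMA-GARCH. Under moment conditions on the process and on the score of the innovations, the estimator is $\sqrt n$-consistent and asymptotically normal in every dimension, whether or not the innovation density is log-concave. When the density is log-concave, the estimator is efficient. In vector ARMA models it is never less efficient than the Gaussian quasi-maximum likelihood estimator, and its $\chi^2$ likelihood ratio regions remain asymptotically valid when log-concavity fails. The proof needs neither an entropy bound for log-concave densities nor a rate of convergence for the fitted density.
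\end{abstract}

\section{Introduction}

Multivariate time series models are usually fitted by the Gaussian quasi-maximum likelihood estimator (GQMLE), which wastes information when the innovations are not Gaussian. Adaptive estimators recover this information by estimating the innovation density; see Kreiss (1987), Drost, Klaassen and Werker (1997) and, for multivariate volatility models, Hafner and Rombouts (2007). They depend on smoothing parameters, which become harder to choose as the dimension grows. The rank-based estimators of Hallin, La Vecchia and Liu (2022) avoid smoothing, but the user must supply a score function.

Chen (2015), building on the work of D\"umbgen, Samworth and Schuhmacher (2011) on regression, proposed to maximize the likelihood jointly over the parameter and over all log-concave innovation densities. This \emph{log-concave maximum likelihood estimator} (LCMLE) has nothing to tune. Chen proved that it is consistent in univariate ARMA and ARMA-GARCH models, even if the true density is not log-concave. His simulations showed large gains over the GQMLE, several of them at densities that are not log-concave. He left the limit distribution open. In the related univariate symmetric location model, Laha (2021) analyzed one-step estimators and conjectured that the maximum likelihood estimator is adaptive.

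For multivariate innovations there are two reasons to doubt that the LCMLE is even $\sqrt n$-consistent:
\begin{enumerate}[(a)]
\item The usual theory of profile likelihood (Murphy and van der Vaart, 2000) asks for a Donsker class of scores and a no-bias condition, and the latter is typically checked through a rate $o(n^{-1/4})$ for the nuisance parameter. In dimension $d\ge2$, no estimator of a log-concave density has worst-case Hellinger error of smaller order than $n^{-1/(d+1)}$ (Kim and Samworth, 2016).
\item If log-concavity fails, the fitted density converges to the log-concave projection of the truth. For $d\ge2$ little is known about the regularity of this projection. The fitted density itself jumps to zero on the boundary of the convex hull of the residuals.
\end{enumerate}

We show that neither difficulty affects the parametric part of the estimator. Under moment conditions on the process and on the score of the innovations, the following statements hold in every dimension:
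\begin{enumerate}[(a)]
\item the profile log-likelihood is locally quadratic and its global maximizer is asymptotically normal, with or without log-concavity;
\item if the innovation density is log-concave, then the LCMLE is efficient and Wilks' theorem holds;
\item in vector ARMA models, the asymptotic covariance matrix of the LCMLE never exceeds that of the GQMLE, and likelihood ratio regions calibrated by the $\chi^2$ distribution have at least their nominal asymptotic coverage.
\end{enumerate}
No symmetry or independence among the coordinates of the innovations is assumed. Statement (c) covers, for example, all finite Gaussian mixtures and all multivariate Student laws with finite variance. It is a likelihood counterpart of the theorem of Chernoff and Savage (1958) on normal-score ranks, which Hallin (1994) extended to univariate time series.

The proof studies the gradient of the maximized log-likelihood with respect to the residuals, and bounds its fluctuations by permuting the residuals under an auxiliary law. Conditioning on the unordered residuals is familiar from rank-based inference (Hallin and Werker, 2003). A change of measure was used to shorten profile likelihood arguments, in a sieve setting, by Lee, Stoltenberg and Mykland (2025). The main new ingredient is a deterministic recursion (Lemma~\ref{Lem:rec}) that limits how steep a fitted log-concave density can be, and that does not require the data to come from a log-concave law.

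Section~\ref{Sec:gen} treats a general dynamic location-scale model. Sections~\ref{Sec:arma} and~\ref{Sec:garch} apply the results to vector ARMA and vector ARMA-GARCH models. The appendix contains the proofs.

\section{Dynamic location-scale models}
\label{Sec:gen}

Let $\{\epsilon_t\}$ be i.i.d.\ in $\R^d$ with law $Q_0$, and let $\mathcal F_t=\sigma(\epsilon_s:s\le t)$. We observe $X_1,\dots,X_n$ from
\[
X_t=\mu_t(\theta_0)+\Sigma_t(\theta_0)\epsilon_t,\qquad \theta_0\in\Theta\subset\R^m .
\]
Here $\mu_t(\theta)$ and $\Sigma_t(\theta)$ are functions of the past, and $\Sigma_t(\theta)$ is lower triangular with positive diagonal. Throughout, $|\cdot|$ is the Euclidean norm of a vector or array, $\partial$ denotes differentiation in $\theta$, $\preceq$ is the positive semidefinite order, and $Qh=\int h\,dQ$.

\subsection{The log-concave maximum likelihood estimator}

Define the residuals and log-Jacobians
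\[
e_t(\theta)=\Sigma_t(\theta)^{-1}\{X_t-\mu_t(\theta)\},\qquad \ell_t(\theta)=-\log\det\Sigma_t(\theta).
\]
In practice $\mu_t,\Sigma_t$ are replaced by versions $\tilde\mu_t,\tilde\Sigma_t$ computed from $X_1,\dots,X_{t-1}$ and fixed initial values. We write $\tilde e_t,\tilde\ell_t$ for the resulting quantities.

Let $\Phi$ be the set of upper semicontinuous concave functions $\phi:\R^d\to[-\infty,\infty)$ that tend to $-\infty$ at infinity. Put
\[
L(Q)=\sup_{\phi\in\Phi}\Big\{Q\phi-\int e^\phi+1\Big\},\qquad F(x_1,\dots,x_n)=nL\Big(\frac1n\sum_{t=1}^n\delta_{x_t}\Big).
\]
Thus $F$ is the largest log-likelihood that a log-concave density gives to the points $x_1,\dots,x_n$. The LCMLE $\hat\theta_n$ is any measurable maximizer over $\Theta$ of the profile log-likelihood
\[
\Upsilon_n(\theta)=F\big(\tilde e_1(\theta),\dots,\tilde e_n(\theta)\big)+\sum_{t=1}^n\tilde\ell_t(\theta).
\]
We write $\psi$ for the maximizer in $L(Q_0)$, so that $e^\psi$ is the log-concave projection of $Q_0$.

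Let $\mathbb G$ be the group of maps $Tx=a+Bx$, where $B$ is lower triangular with positive diagonal. Then
\[
e_t(\theta)=T_t(\theta)\epsilon_t=a_t(\theta)+B_t(\theta)\epsilon_t,
\]
where $T_t(\theta)\in\mathbb G$ is $\mathcal F_{t-1}$-measurable and $T_t(\theta_0)=\id$. Our basic conditions are:
\begin{enumerate}
\item[\textbf{(A.1)}] $Q_0$ has a density $f_0$ and a finite mean.
\item[\textbf{(A.2)}] $\Theta$ is compact. The pair $(\mu_t,\Sigma_t)$ is continuous on $\Theta$ and is a fixed measurable function of $(\epsilon_{t-1},\epsilon_{t-2},\dots)$. Also $\E\sup_\Theta|\ell_t|<\infty$.
\item[\textbf{(A.3)}] For $\theta\ne\theta_0$, the map $T_t(\theta)$ is not almost surely equal to a fixed element of $\mathbb G$.
\item[\textbf{(A.4)}] $\tilde e_t$ and $\tilde\ell_t$ are continuous, and $\sup_\Theta(|\tilde e_t-e_t|+|\tilde\ell_t-\ell_t|)=O(\varrho^t)$ a.s.\ for some $\varrho<1$.
\end{enumerate}
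Condition \textbf{(A.3)} expresses identifiability, since a fixed affine map can be absorbed into the unknown density.

\subsection{Theoretical properties}

The first result is the multivariate form of the consistency theorems of Chen (2015), and its proof follows his.

\begin{thm}[Existence and consistency]
\label{Thm:cons}
Under \textbf{(A.1)}--\textbf{(A.4)}, almost surely $\Upsilon_n$ attains a finite maximum for all large $n$, and $\hat\theta_n\to\theta_0$.
\end{thm}

Let $\mathfrak g$ be the space of $d\times(d+1)$ matrices $W=(\alpha,\beta)$ with $\alpha\in\R^d$ and $\beta$ lower triangular. We write $Wx=\alpha+\beta x$ and $\tr W=\tr\beta$. For $j=1,\dots,m$ put
\[
W_{tj}(\theta)=-\Sigma_t^{-1}(\partial_j\mu_t,\ \partial_j\Sigma_t)\in\mathfrak g,\qquad\text{so that}\qquad \partial_je_t=W_{tj}e_t,\quad \partial_j\ell_t=\tr W_{tj}.
\]
Let $W_t=(W_{t1},\dots,W_{tm})$ and $W^c_{tj}=W_{tj}(\theta_0)-\E W_{tj}(\theta_0)$. We assume that for some $r,k>2$:
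\begin{enumerate}
\item[\textbf{(B.1)}] $f_0$ is weakly differentiable, and $s_0=\nabla f_0/f_0$ satisfies $\E\{(1+|\epsilon_t|)|s_0(\epsilon_t)|\}^r<\infty$.
\item[\textbf{(B.2)}] On a closed ball $V\subset\Theta$ centered at $\theta_0$, the pair $(\mu_t,\Sigma_t)$ is $C^2$, and \textbf{(A.4)} holds also for first derivatives. With $U_t=3+\sup_V|e_t|+\sup_V|\partial e_t|+\sup_V|W_t|$,
\[
\E U_t^k+\E\sup_V|B_t^{-1}|^r+\E\sup_V|\partial W_t|<\infty .
\]
\item[\textbf{(B.3)}] If $\sum_jh_jW^c_{tj}=0$ a.s., then $h=0$.
\item[\textbf{(B.4)}] $\dfrac d{r+d-1}+\dfrac1k<\dfrac12$.
\end{enumerate}
Note that \textbf{(B.4)} implies $r>d+1$ and $1/r+1/k<1/2$. For $W\in\mathfrak g$, the true and the projected scores are
\[
S_0[W](x)=s_0(x)^TWx+\tr W,\qquad S_*[W](x)=\nabla\psi(x)^TWx+\tr W .
\]
Define $m\times m$ matrices $H,J$ and a vector $\Delta_n$ by
\[
H_{ij}=\E\{S_*[W^c_{ti}]S_0[W^c_{tj}]\}(\epsilon_t),\quad J_{ij}=\E\{S_*[W^c_{ti}]S_*[W^c_{tj}]\}(\epsilon_t),\quad \Delta_{nj}=\frac1{\sqrt n}\sum_{t=1}^nS_*[W^c_{tj}](\epsilon_t).
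\]

\begin{thm}[Asymptotic normality]
\label{Thm:main}
Assume \textbf{(A.1)}--\textbf{(A.4)} and \textbf{(B.1)}--\textbf{(B.4)}. Then $H$ and $J$ are finite, and $H$ is symmetric and positive definite. For every sequence $\delta_n\to0$,
\begin{equation}
\label{Eq:quad}
\sup_{|h|\le\sqrt n\delta_n}\frac{\big|\Upsilon_n(\theta_0+h/\sqrt n)-\Upsilon_n(\theta_0)-h^T\Delta_n+\frac12h^THh\big|}{1+|h|^2}\stackrel{P}{\to}0 .
\end{equation}
Consequently,
\[
\sqrt n(\hat\theta_n-\theta_0)=H^{-1}\Delta_n+o_P(1)\stackrel{d}{\to}N(0,H^{-1}JH^{-1}),
\]
and $2\{\Upsilon_n(\hat\theta_n)-\Upsilon_n(\theta_0)\}=\Delta_n^TH^{-1}\Delta_n+o_P(1)$.
\end{thm}

If $f_0$ is log-concave, then $S_*=S_0$ and $H=J$. This gives the next statement.

\begin{cor}[Efficiency]
\label{Cor:eff}
If in addition $f_0$ is log-concave, then $\sqrt n(\hat\theta_n-\theta_0)\stackrel{d}{\to}N(0,J^{-1})$ and $2\{\Upsilon_n(\hat\theta_n)-\Upsilon_n(\theta_0)\}\stackrel{d}{\to}\chi^2_m$.
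\end{cor}

\noindent\textbf{Remarks}:
\begin{enumerate}[1.]
\item To see why this is efficiency, suppose that $f_0$ were known up to an element of $\mathbb G$. The score for $\theta_j$ would be $S_0[W_{tj}(\theta_0)](\epsilon_t)$, and the nuisance scores would be $S_0[W](\epsilon_t)$ with $W\in\mathfrak g$ fixed. Projecting out the latter leaves $S_0[W^c_{tj}](\epsilon_t)$. So $J^{-1}$ is the information bound even in this parametric model.
\item Nothing is assumed about the projection $\psi$. The integrability of $\nabla\psi$ and the positivity of $H$ are conclusions of the theorem.
\item If \textbf{(B.1)} holds for every $r$, then any $k>2$ satisfies \textbf{(B.4)} for large $r$, whatever the dimension. This is the case for finite Gaussian mixtures, Student laws and products of Laplace or logistic laws.
\item Densities with jumps, such as the exponential, do not satisfy \textbf{(B.1)} and are not covered. We do not claim that the dependence of \textbf{(B.4)} on $d$ is necessary.
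\end{enumerate}

The argument is easiest to describe for a vector AR(1) model.
\begin{enumerate}[1.]
\item The gradient of $\Upsilon_n$ is $-\sum_tg_tX_{t-1}^T$, where $g_t$ is the derivative of $F$ with respect to the $t$-th residual. Each $g_t$ is a supergradient of the fitted log-density. Apart from a negligible set of very steep terms, the $g_t$ are close on average to $\nabla\psi(e_t)$. No rate is needed.
\item If the residuals at $\theta$ were i.i.d., their order would be uniformly random given their values. The errors $g_t-\nabla\psi(e_t)$ would then contribute $o(\sqrt n)$ to the gradient, with Gaussian tails, however complicated the fitted density is.
\item At $\theta=\theta_0+h/\sqrt n$ the residuals are not i.i.d., but treating them as such costs only a factor $e^{C(1+|h|^2)}$. The Gaussian tails absorb this factor, and integrating the gradient gives \eqref{Eq:quad}.
\end{enumerate}

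\section{Vector ARMA models}
\label{Sec:arma}

Consider
\[
X_t=\sum_{i=1}^pA_iX_{t-i}+\sum_{i=1}^qM_i\epsilon_{t-i}+\epsilon_t,
\]
where the coefficient matrices are $C^2$ functions of $\theta$ on a neighborhood of $\Theta$, and $\E\epsilon_t$ is unrestricted. Put $\mathbf A_\theta(z)=I-\sum A_iz^i$, $\mathbf M_\theta(z)=I+\sum M_iz^i$ and $\Pi_\theta=\mathbf M_\theta^{-1}\mathbf A_\theta$. We impose the usual conditions:
\begin{enumerate}
\item[\textbf{(C.1)}] $\Theta$ is compact with $\theta_0$ in its interior, and $\det\mathbf A_\theta(z)\det\mathbf M_\theta(z)\ne0$ for $|z|\le1$ and $\theta\in\Theta$.
\item[\textbf{(C.2)}] $\Pi_\theta\ne\Pi_{\theta_0}$ for $\theta\ne\theta_0$, and the partial derivatives $\partial_j\Pi_{\theta_0}$ are linearly independent.
\end{enumerate}
Here $\Sigma_t=I$, so we may regard $W^c_t=(W^c_{t1},\dots,W^c_{tm})$ as a $d\times m$ matrix. With $\Gamma=\operatorname{Cov}(\epsilon_t)$, the GQMLE has asymptotic covariance matrix $V_G=\{\E(W_t^c)^T\Gamma^{-1}W^c_t\}^{-1}$ (Dunsmuir and Hannan, 1976).

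\begin{thm}[Comparison with the GQMLE]
\label{Thm:arma}
Let $\{X_t\}$ be the stationary solution. Assume \textbf{(C.1)}, \textbf{(C.2)}, \textbf{(B.1)}, \textbf{(B.4)} and $\E|\epsilon_t|^k<\infty$. Then Theorems~\ref{Thm:cons} and~\ref{Thm:main} apply. Moreover, whether or not $f_0$ is log-concave:
\begin{enumerate}[(i)]
\item $H\succeq J\succeq V_G^{-1}$, and hence $H^{-1}JH^{-1}\preceq V_G$.
\item If the columns of $W_t^c$ do not almost surely lie in a fixed proper subspace of $\R^d$, then $H^{-1}JH^{-1}=V_G$ only when $Q_0$ is Gaussian.
\item For every $x>0$, $\lim_n\P\big[2\{\Upsilon_n(\hat\theta_n)-\Upsilon_n(\theta_0)\}\le x\big]\ge\P(\chi^2_m\le x)$.
\end{enumerate}
\end{thm}

\noindent\textbf{Remarks}:
\begin{enumerate}[1.]
\item The condition in (ii) holds for every unrestricted vector autoregression, and always when $d=1$.
\item By (iii), a valid confidence region needs no sandwich estimator. By \eqref{Eq:quad} and (i), its limiting shape is an ellipsoid that fits inside the Gaussian Wald ellipsoid of the same nominal level.
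\item If $\E\epsilon_t=0$, then $\E W_t=0$. For log-concave $f_0$, the LCMLE then attains the bound for a completely known density.
\item Without log-concavity the LCMLE need not be optimal. In univariate regression, Feng, Kao, Xu and Samworth (2024) showed that the loss $-\psi$ can be much worse than the best convex loss.
\end{enumerate}

\section{Vector ARMA-GARCH models}
\label{Sec:garch}

Now replace $\epsilon_t$ in the ARMA equation by $\eta_t=\operatorname{diag}(\sigma_{1t},\dots,\sigma_{dt})\epsilon_t$, where
\[
\sigma_{it}^2=1+\sum_{j=1}^{p'}\alpha_{ij}\eta_{i,t-j}^2+\sum_{j=1}^{q'}\beta_{ij}\sigma^2_{i,t-j},\qquad p'\ge1,\quad q'\ge0 .
\]
This is the constant correlation model of Bollerslev (1990) with an ARMA mean. The scales and correlations of $\epsilon_t$ belong to the unknown density, which is why the intercepts equal one. For $d=1$ this is the normalization used by Chen (2015). The vector $\theta$ consists of the ARMA parameters and all the $\alpha_{ij},\beta_{ij}$. Write $\mathcal A_i(z)=\sum_j\alpha_{ij}z^j$ and $\mathcal B_i(z)=1-\sum_j\beta_{ij}z^j$, and assume:
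\begin{enumerate}
\item[\textbf{(C.3)}] On $\Theta$, all $\alpha_{ij},\beta_{ij}$ are positive and $\sum_j\beta_{ij}<1$. At $\theta_0$, the polynomials $\mathcal A_i$ and $\mathcal B_i$ are coprime for each $i$.
\item[\textbf{(C.4)}] $\{X_t\}$ is the strictly stationary causal solution, and $\E|X_t|^\nu<\infty$ for some $\nu>0$.
\end{enumerate}

\begin{thm}[Asymptotic normality in ARMA-GARCH]
\label{Thm:garch}
Assume \textbf{(B.1)}, \textbf{(B.4)} and \textbf{(C.1)}--\textbf{(C.4)}, with \textbf{(C.2)} referring to the ARMA parameters. Suppose that either
\begin{enumerate}[(i)]
\item $p=q=0$ and $\E|\epsilon_t|^k<\infty$; or
\item $\E|X_t|^{\max(2k,r)}<\infty$.
\end{enumerate}
Then Theorems~\ref{Thm:cons} and~\ref{Thm:main} apply, and so does Corollary~\ref{Cor:eff} if $f_0$ is log-concave.
\end{thm}

\noindent\textbf{Remark}: Case (i) includes integrated GARCH, and Student innovations with any number of degrees of freedom above two. The GQMLE needs a finite fourth moment of the innovations to be $\sqrt n$-consistent.

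\section{Appendix}

\subsection{Preliminaries}

The letters $c,C$ denote positive constants that depend only on the model, on $Q_0$ and on fixed exponents. Other dependence is shown by a subscript. Let $D_1$ be the first Mallows (Wasserstein) distance, and let $\mathcal Q_o$ be the set of laws not supported on a hyperplane. The next lemma collects Theorem~2.2, Remarks~2.3--2.4, Lemma~2.13 and Theorems~2.14--2.15 of D\"umbgen, Samworth and Schuhmacher (2011).

\begin{lem}[Log-concave projection]
\label{Lem:dss}
Let $Q\in\mathcal Q_o$. If $Q$ has no finite mean, then $L(Q)=-\infty$. Otherwise:
\begin{enumerate}[(i)]
\item $L(Q)$ is finite and has a unique maximizer $\psi_Q$. The function $e^{\psi_Q}$ is a density, positive in the interior of the convex support of $Q$ and zero outside the convex support.
\item $Q\chi\le\int\chi e^{\psi_Q}$ whenever $\psi_Q+t\chi\in\Phi$ for some $t>0$.
\item Transforming $Q$ by an invertible map $x\mapsto a+Bx$ subtracts $\log|\det B|$ from $L(Q)$.
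\item If $D_1(Q_n,Q)\to0$ and $x_n\to x$, then $L(Q_n)\to L(Q)$ and $\limsup\psi_{Q_n}(x_n)\le\psi_Q(x)$. If $x$ is not on the boundary of the convex support of $Q$, then $\psi_{Q_n}(x_n)\to\psi_Q(x)$.
\end{enumerate}
Furthermore, $\mathcal Q_o$ is weakly open and $L$ is weakly upper semicontinuous on it.
\end{lem}

Subtracting $\E\epsilon_t$ from the innovations and from all residuals changes neither $\Upsilon_n$, the scores nor the validity of the general assumptions. We may therefore suppose that $0$ is interior to the convex support of $Q_0$. By (iv) and concavity, there are constants $c_0\le1\le C_0$ and an open $D_1$-neighborhood $\mathcal N$ of $Q_0$ such that every $\phi=\psi_Q$ with $Q\in\mathcal N$ satisfies
\begin{equation}
\label{Eq:env}
\phi(x)\ge-C_0\ \text{ for }|x|\le c_0,\qquad \phi(x)\le C_0-c_0|x|\ \text{ for all }x .
\end{equation}

We also use the following \emph{rigidity} property: at most one element of $\mathbb G$ carries a given log-concave density to another. Indeed, $B$ is determined by the Cholesky factors of the two covariance matrices, and $a$ is then determined by the means.

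For $T\in\mathbb G$, let $f_T$ be the density of $T\epsilon_t$, and put $|T-\id|=|a|+|B-I|$.

\begin{lem}[Smoothness of $f_0$]
\label{Lem:smooth}
Under \textbf{(B.1)} and \textbf{(B.4)}, $f_0$ has a bounded continuous version. There is an integrable function $\bar f(x)\ge f_0(x)+(1+|x|)^{-d-1}$ such that
\begin{equation}
\label{Eq:harnack}
f_0(x)\le2^r\{f_0(y)+|y-x|^r\bar f(x)\}\quad\text{for all }x,y,
\end{equation}
and, whenever $|T-\id|\le c$,
\begin{equation}
\label{Eq:fT}
f_T\le C(f_0+|T-\id|^r\bar f),\qquad \big|\sqrt{f_T}-\sqrt{f_0}\big|\le C|T-\id|\sqrt{\bar f}.
\end{equation}
\end{lem}

\begin{proof}
The function $v=f_0^{1/r}$ lies in $W^{1,r}(\R^d)$, and $(1+|x|)\nabla v\in L^r$. Since $r>d$, it is bounded and continuous. Fix $p\in(d,r)$. If $|y-x|\le(1+|x|)/2$, then Morrey's inequality on the ball of radius $|y-x|$ about $x$ gives
\[
|v(y)-v(x)|\le\frac{C|y-x|}{1+|x|}\,\mathcal M(x)^{1/p},
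\]
where $\mathcal M$ is the Hardy--Littlewood maximal function of $(1+|x|)^p|\nabla v|^p$. By the maximal theorem, $\bar f=C\mathcal M^{r/p}+f_0+(1+|x|)^{-d-1}$ is integrable. This proves \eqref{Eq:harnack} for $|y-x|\le1/2$, and otherwise it follows from $\bar f\ge f_0$. Since $|T^{-1}x-x|\le C|T-\id|(1+|x|)$, we also have $|f_T^{1/r}-v|\le C|T-\id|\bar f^{1/r}$, which implies \eqref{Eq:fT}.
\end{proof}

The last preliminary uses the martingale of sampling without replacement (Serfling, 1974). It also uses Theorem~2.1 of Bercu and Touati (2008): square integrable martingale differences $\xi_t$ satisfy
\begin{equation}
\label{Eq:bt}
\P\Big\{\Big|\sum\xi_t\Big|\ge x,\ \sum(\xi_t^2+\E_{t-1}\xi_t^2)\le y\Big\}\le2e^{-x^2/(2y)}.
\end{equation}

\begin{lem}[A permutation inequality]
\label{Lem:perm}
Let $Y_1,\dots,Y_N$ be i.i.d. Let $G_1,\dots,G_N$ be vector-valued functions of $(Y_1,\dots,Y_N)$ that are permuted along with the $Y_t$, and let $\bar G$ be their average. Let the vector $w_t$ be a function of $Y_1,\dots,Y_{t-1}$. Fix $q>2$ and $b>0$, put $\omega_t=\{N/(N-t+1)\}^{1/2+1/q}$, and define
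\[
\mathcal E=\Big\{\sum|G_t|^q\le N,\quad\sum\langle G_t,w_t\rangle^2+\sum\omega_t|w_t|^2\le bN\Big\}.
\]
Then, with constants depending only on $q$ and the dimension,
\[
\P\Big(\mathcal E,\ \Big|\sum\langle G_t-\bar G,w_t\rangle\Big|>x\sqrt{bN}\Big)\le Ce^{-cx^2}\qquad(x>0).
\]
\end{lem}

\begin{proof}
Condition on the unordered sample. This fixes $\sum|G_t|^q$, which we may assume to be at most $N$. Let $m_t$ be the average of $G_t,\dots,G_N$. Then $\xi_t=G_t-m_t$ are martingale differences, and H\"older's inequality gives
\[
|m_t|^2\le\E_{t-1}|G_t|^2\le v_t:=\{N/(N-t+1)\}^{2/q}\le\omega_t .
\]
Write the sum as $\sum\langle\xi_t,w_t\rangle+\sum\langle m_t-m_1,w_t\rangle$. For the first term, the normalizer in \eqref{Eq:bt} is at most $\sum(2\langle G_t,w_t\rangle^2+3v_t|w_t|^2)$, which is at most $3bN$ on $\mathcal E$.

For the second term, $m_t-m_1=-\sum_{s<t}\xi_s/(N-s)$. By H\"older's inequality, the normalizer of each coordinate of this martingale is at most
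\[
\sum_{s<t}\frac{2|G_s|^2+3v_s}{(N-s)^2}\le CN^{2/q}(N-t+1)^{-1-2/q}=C\omega_t^2/N .
\]
Hence $Z_t=\sqrt N|m_t-m_1|/\omega_t$ satisfies $\E e^{cZ_t^2}\le C$. On $\mathcal E$, the second term is at most $\sqrt{bN}(N^{-1}\sum\omega_tZ_t^2)^{1/2}$ in absolute value. Since $\sum\omega_t\le CN$, Jensen's inequality gives $\E\exp(cN^{-1}\sum\omega_tZ_t^2)\le C$, and the claim follows.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{Thm:cons}]
Let $Q_\theta$ be the law of $e_t(\theta)$, which has a density. Apply the uniform ergodic theorem to $\ell_t$, and to $h(e_t)$ for $h$ in a countable convergence-determining class of bounded Lipschitz functions. By \textbf{(A.4)}, the following holds almost surely: whenever $\theta_n\to\theta$, the empirical law of the $\tilde e_t(\theta_n)$ converges weakly to $Q_\theta$, and $n^{-1}\sum\tilde\ell_t(\theta_n)\to\E\ell_t(\theta)$.

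By Lemma~\ref{Lem:dss} and compactness, $\Upsilon_n$ is eventually finite and continuous, so it attains its maximum. Also $\Upsilon_n(\theta_0)/n\to L(Q_0)+\E\ell_t(\theta_0)$. By upper semicontinuity, every limit point $\theta$ of $\hat\theta_n$ satisfies
\[
L(Q_\theta)+\E\log\det B_t(\theta)\ge L(Q_0).
\]
In particular $\phi=\psi_{Q_\theta}$ exists, and the left side equals $\E\,Q_0\{\phi\circ T_t(\theta)+\log\det B_t(\theta)\}$. The function in braces is a concave log-density, so by uniqueness it equals $\psi$ almost surely. By rigidity, $T_t(\theta)$ is almost surely fixed, and \textbf{(A.3)} gives $\theta=\theta_0$.
\end{proof}

The proof of Theorem~\ref{Thm:main} needs four intermediate results. Using \textbf{(B.4)}, fix $2<r_1<r_2<r$ such that
\begin{equation}
\label{Eq:exp}
\frac1{r_1}+\frac1k<\frac12,\qquad\frac{r_2-1}{r+d-1}>\frac12+\frac1k,\qquad\text{and put}\quad M_n=\Big(\frac n{\log^2n}\Big)^{1/(r+d-1)} .
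\end{equation}

Let $\phi\in\Phi$ satisfy \eqref{Eq:env}. If $g$ is a supergradient of $\phi$ at $x$, we call $\iota=\phi(x)-g^Tx$ its \emph{intercept}. The tangent plane is at least $-C_0$ on the ball of radius $c_0$, so
\begin{equation}
\label{Eq:iota}
c_0|g|\le\iota+C_0 .
\end{equation}
For $M\ge2C_0$ define the envelope
\[
\phi_M(x)=\sup_{\lambda\ge1}\{\lambda\phi(x/\lambda)-M(\lambda-1)\}.
\]
It is concave, because the expression in braces is jointly concave in $(x,\lambda)$. It satisfies $\phi_M\ge\phi$, the bounds \eqref{Eq:env}, and
\begin{equation}
\label{Eq:dil}
\phi_M(\lambda x)\ge\lambda\phi_M(x)-M(\lambda-1)\qquad(\lambda\ge1).
\end{equation}
By \eqref{Eq:dil} all its intercepts are at most $M$, so $\phi_M$ is $(2M/c_0)$-Lipschitz. If $\phi$ has an intercept at most $M$ at $x$, then bounding $\phi$ by that tangent plane shows that $\phi_M(x)=\phi(x)$.

Let $\mathcal X_n$ be the open set of configurations $\mathbf x=(x_1,\dots,x_n)$ whose empirical law $P_n$ lies in $\mathcal N$. For such a configuration put $\phi=\psi_{P_n}$, which has compact domain. For a unit vector $\omega$, let $R=R_M(\omega)$ be the largest maximizer of the quasi-concave function $s\mapsto\{\phi(s\omega)-M\}/s$ on $(0,\infty)$. Since $\phi_M(s\omega)=M+s\sup_{s'\le s}\{\phi(s'\omega)-M\}/s'$, we have $\phi_M(s\omega)=\phi(s\omega)$ for $s\le R$, and
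\begin{equation}
\label{Eq:ray}
\phi_M(\lambda R\omega)=\lambda\phi(R\omega)-M(\lambda-1)\le\phi(R\omega)-M(\lambda-1)/2\qquad(\lambda\ge1).
\end{equation}
We measure the steep part of the fitted density by
\[
\tau(M)=\int_{S^{d-1}}R_M(\omega)^d\exp\{\phi(R_M(\omega)\omega)\}\,d\omega .
\]
By \eqref{Eq:env}, $\tau(M)\le C$. Integrating \eqref{Eq:ray} in polar coordinates gives
\begin{equation}
\label{Eq:steep}
\int_{\{\phi_M>\phi\}}e^{\phi_M}\le\int_{\{|x|>R_M(x/|x|)\}}e^{\phi_M}\le C\tau(M)/M .
\end{equation}

\begin{lem}[The gradient of $F$]
\label{Lem:grad}
\begin{enumerate}[(i)]
\item If $\mathbf x,\mathbf y\in\mathcal X_n$ and $\max_t|x_t-y_t|\le c_0$, then $|F(\mathbf x)-F(\mathbf y)|\le Cn\max_t|x_t-y_t|$.
\item Suppose that $F$ is differentiable at $\mathbf x\in\mathcal X_n$, and let $g_t=\nabla_{x_t}F(\mathbf x)$. Then $g_t$ is a supergradient of $\phi$ at $x_t$. With $\iota_t$ denoting its intercept,
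\begin{equation}
\label{Eq:gsum}
\sum_tg_t=0,\qquad\sum_tg_tx_t^T=-nI,\qquad\frac1n\sum_t(\iota_t-M)_+\le C\tau(M).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $\sigma=\max|x_t-y_t|/c_0$ and $\phi^+(z)=(1+\sigma)\phi(z/(1+\sigma))$. Concavity and \eqref{Eq:env} give $\phi^+(y_t)\ge\phi(x_t)-C_0\sigma$ and $\int e^{\phi^+}\le1+C\sigma$. Hence $F(\mathbf y)\ge F(\mathbf x)-Cn\sigma$. Now exchange $\mathbf x$ and $\mathbf y$.

(ii) For $0<\sigma<1$, moving $x_t$ to $x_t+\sigma z$ changes $F$ by at least $\phi(x_t+\sigma z)-\phi(x_t)\ge\sigma\{\phi(x_t+z)-\phi(x_t)\}$. So $g_t$ is a supergradient. The two identities follow by differentiating Lemma~\ref{Lem:dss}(iii).

For the inequality, define $\phi^\sigma$ like $\phi_M$, with the supremum restricted to $1\le\lambda\le1+\sigma$. Along a ray, $\phi$ decreases beyond $R$, by \eqref{Eq:ray} and concavity. Therefore $\phi^\sigma(s\omega)$ equals $\phi(s\omega)$ for $s\le R$, is at most $\phi(R\omega)$ for $R\le s\le(1+\sigma)R$, and is at most $\phi(s\omega/(1+\sigma))$ for larger $s$. With \eqref{Eq:steep}, this gives $\int e^{\phi^\sigma}\le1+C\sigma\tau(M)$.

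Let $\mathbf x^\sigma$ be obtained by multiplying by $1+\sigma$ those $x_t$ for which $\iota_t>M$. Using $\phi^\sigma\ge\phi$ as a candidate,
\[
F(\mathbf x^\sigma)-F(\mathbf x)\ge\sigma\sum_{\iota_t>M}\{\phi(x_t)-M\}-Cn\sigma\tau(M).
\]
The left side is $\sigma\sum_{\iota_t>M}g_t^Tx_t+o(\sigma)$. Divide by $\sigma$ and let $\sigma\downarrow0$.
\end{proof}

Call a configuration \emph{regular}, with constant $C_1$, if there is a measure $\mu$ of total mass at most $C_1$ such that
\begin{equation}
\label{Eq:reg}
P_n(D)\le C_1\Big\{P_n(D+z)+(|z|+s)^r\mu(3D)+\frac{\log^2n}n\Big\}
\end{equation}
for all $|z|\le1$ and all axis-parallel cubes $D\subset\{|x|\le n\}$ of side $s\in[1/n,1]$. Here $3D$ is the concentric cube of side $3s$.

\begin{lem}[Decay of the steep part]
\label{Lem:rec}
There are constants $M_0$ and $C$, depending on $C_1$, such that for large $n$ every regular $\mathbf x\in\mathcal X_n$ satisfies $\tau(M)\le CM^{1-r_2}$ for all $M\in\{M_0,4M_0,4^2M_0,\dots\}$ with $M\le M_n$.
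\end{lem}

\begin{proof}
The optimality of $\phi$ forces many data points just inside its steep part, and few just outside. Regularity says that the two counts are comparable.

Fix $K\ge1$, to be chosen later; the constants $c,C$ do not depend on $K$. Let $M_0\le M\le M_n$, where $M_0$ is large in terms of $K$. Put
\[
\rho=K/M\le1,\qquad\lambda=1+\rho,\qquad\kappa=K/(16r\log M),
\]
and define
\[
\chi=\phi_M-\phi,\qquad\zeta(x)=\Big\{(1+\kappa)\phi(x)-\frac{\phi_{4M}(\lambda x)+2K}\lambda\Big\}_+ .
\]
On the domain of $\phi$, both $\phi+t\chi$ and $\phi-t\zeta$ are concave for small $t>0$, the latter as a minimum of two concave functions. Lemma~\ref{Lem:dss}(ii) and \eqref{Eq:steep} give
\begin{equation}
\label{Eq:opt}
P_n\chi\le\int\chi e^\phi\le C\tau(M)/M,\qquad\int\zeta e^\phi\le P_n\zeta .
\end{equation}

\textbf{(a) A lower bound for $\int\zeta e^\phi$.} Let $R=R_{4M}(\omega)$. Since $R^de^{\phi(R\omega)/2}\le C$, the directions with $\phi(R\omega)<-2r\log M$ contribute at most $CM^{-r}$ to $\tau(4M)$. In any other direction, take $x=\sigma R\omega$ with $1-\rho/8\le\sigma\le1$. Then $\lambda\sigma-1\ge3\rho/4$, so \eqref{Eq:ray} and concavity give
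\[
\phi_{4M}(\lambda x)\le\lambda\sigma\phi(R\omega)-3K,\qquad\phi(x)\ge\sigma\phi(R\omega)-C_0\rho/8 .
\]
It follows that $e^{\phi(x)}\ge ce^{\phi(R\omega)}$, that $\kappa\phi(x)\ge-3K/16$, and that $\zeta(x)\ge K/2-K/16-3K/16=K/4$. Hence
\begin{equation}
\label{Eq:low}
\int\zeta e^\phi\ge cK\rho\{\tau(4M)-CM^{-r}\}.
\end{equation}

\textbf{(b) The support of $\zeta$.} By \eqref{Eq:dil}, $\zeta\le(2K+\kappa\phi)_+\le3K$. Suppose that $\zeta(x)>0$. Then $x$ lies in the convex set $\mathcal K=\{\phi\ge-32r\log M\}$. Since $\phi_{4M}\ge\phi$ and $\lambda\kappa C_0\le K/4$, we also have
\begin{equation}
\label{Eq:drop}
\phi(\lambda x)\le\lambda\phi(x)-7K/4\le\phi(x)-K .
\end{equation}
By concavity, $\phi(\sigma x)\le C_0-M(\sigma-1)$ for all $\sigma\ge\lambda$. Thus $x\in\mathcal K\setminus\sigma^{-1}\mathcal K$ for $\sigma=1+C_K(\log M)/M$.

Tile $\R^d$ by cubes of side $s=c\rho$, with $c$ small, and let $\mathcal D$ be the set of cubes that meet $\{\zeta>0\}$. The set $\mathcal K$ lies between the centered balls of radii $c_0$ and $C\log M$. So the cubes in $\mathcal D$ lie in $(1+C\rho)\mathcal K\setminus(\sigma^{-1}-C\rho)\mathcal K$, and comparing volumes gives
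\[
|\mathcal D|\le C_KM^{d-1}\log^{d+1}M .
\]

\textbf{(c) Just outside this support, $\chi$ is large.} Let $\zeta(x)>0$. By \eqref{Eq:dil} and \eqref{Eq:drop}, $\chi(\lambda x)\ge3K/4$. Put $\nu=1+\rho/8$ and $y=\nu\lambda x-(\nu-1)z$, where $|z|\le c_0/2$. Concavity gives $\phi(y)\le\nu\phi(\lambda x)+K/8$. The Lipschitz bound and \eqref{Eq:dil} give $\phi_M(y)\ge\nu\phi_M(\lambda x)-K/4$. Hence $\chi\ge K/4$ on the ball of radius $c_0\rho/16$ about $\nu\lambda x$.

Translate each $D\in\mathcal D$ so that its center is multiplied by $\nu\lambda$. The translated cubes are disjoint and lie in $\{\chi\ge K/4\}$, and each translation has length at most $C\rho\log M\le1$. Summing \eqref{Eq:reg} over $\mathcal D$ yields
\[
P_n(\zeta>0)\le CP_n(\chi\ge K/4)+C_K\Big(\frac{\log^rM}{M^r}+M^{d-1}\log^{d+1}M\,\frac{\log^2n}n\Big)\le\frac{C\tau(M)}{KM}+C_KM^{-r_2}.
\]
The last step uses \eqref{Eq:opt} and $M\le M_n$.

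\textbf{(d) The recursion.} Combining this bound with \eqref{Eq:opt}, \eqref{Eq:low} and $\zeta\le3K$, we obtain
\[
\tau(4M)\le CK^{-2}\tau(M)+C_KM^{1-r_2}.
\]
Choose $K$ so that $CK^{-2}\le4^{-r}$, and iterate from $\tau(M_0)\le C$.
\end{proof}

We now apply these lemmas to residuals. Fix $\delta_n\to0$, with $\sqrt n\delta_n\to\infty$ without loss of generality, and let $V_n=\{\theta:|\theta-\theta_0|\le\delta_n\}$. Put $t_0=\lceil\log^2n\rceil$, and define $\mathbf x(\theta)$ by
\[
x_t(\theta)=\tilde e_t(\theta)\ \text{ for }t\le t_0,\qquad x_t(\theta)=e_t(\theta)\ \text{ for }t>t_0 .
\]
Since $|e_t(\theta)-\epsilon_t|\le\delta_nU_t$, the empirical law of $\mathbf x(\theta)$ converges to $Q_0$ in $D_1$, uniformly on $V_n$ and almost surely. So eventually $\mathbf x(\theta)\in\mathcal X_n$ for all $\theta\in V_n$.

Let $V_n'$ be the set of $\theta\in V_n$ such that $F$ is differentiable at $\mathbf x(\theta)$. For each $\theta$, the vector $\mathbf x(\theta)$ has a density. By the theorems of Rademacher and Fubini, almost surely and for large $n$, the set $V_n'$ contains $\theta_0$ and has full measure in $V_n$. Set $g_t=0$ where $F$ is not differentiable, and let $g_t^\circ=g_t\mathbf 1\{|g_t|\le M_n\}$.

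\begin{prop}[Convergence of the fitted scores]
\label{Prop:score}
Under the conditions of Theorem~\ref{Thm:main}, let $u:\R^d\to\R^d$ be bounded and continuous. Almost surely, uniformly in $\theta\in V_n'$,
\begin{gather}
\label{Eq:heavy}
\sum_{t\le t_0}(1+|g_t|)+\sum_{t\le n}|g_t-g_t^\circ|=o(n^{1/2-1/k}),\\
\label{Eq:light}
\frac1n\sum_{t\le n}|g^\circ_t-u(x_t)|^{r_1}\to Q_0|\nabla\psi-u|^{r_1}<\infty .
\end{gather}
Moreover, the intercept $\iota(x)=\psi(x)-x^T\nabla\psi(x)$ lies in $L^{r_1}(Q_0)$, and for $M\in\{M_0,4M_0,\dots\}$,
\begin{equation}
\label{Eq:pop}
\E\nabla\psi(\epsilon_t)=0,\qquad\E\nabla\psi(\epsilon_t)\epsilon_t^T=-I,\qquad\int_{\{\psi_M>\psi\}}e^{\psi_M}\le CM^{-r_2}.
\end{equation}
\end{prop}

\begin{proof}
\textbf{(a) Regularity.} Take an $n^{-3}$-net of $V$, and all boxes in $\{|x|\le2n\}$ with corners in $n^{-2}\mathbb Z^d$. For a net point $\theta'$ and a box $A$, let
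\[
N(A)=\sum_{t_0<t\le n}\mathbf 1\{e_t(\theta')\in A\},\qquad\bar N(A)=\sum_{t_0<t\le n}\int_Af_{T_t(\theta')} .
\]
Successive conditioning gives $\E e^{N-2\bar N}\le1$ and $\E e^{\bar N/2-N}\le1$. There are polynomially many pairs $(\theta',A)$. By the Borel--Cantelli lemma, eventually all of them satisfy
\[
N\le2\bar N+\log^2n,\qquad\bar N\le2N+2\log^2n .
\]

Given $\theta\in V$, choose the nearest net point $\theta'$. Since $\max_{t\le n}U_t=o(n^{1/k})$ almost surely, eventually $\max_t|e_t(\theta)-e_t(\theta')|\le n^{-2}$. Given $D$ and $z$ as in \eqref{Eq:reg}, choose a box $A^+\subset3D$ that contains the $n^{-2}$-neighborhood of $D$. Choose also a box $A^-$ of volume at least $(s/2)^d$ whose $n^{-2}$-neighborhood lies in $D+z$. Apply \eqref{Eq:harnack} to $T^{-1}x$ and $T^{-1}y$, and integrate over $x\in A^+$ and $y\in A^-$. This gives
\[
\int_{A^+}f_T\le C\int_{A^-}f_T+C(|z|+s)^r|B^{-1}|^r\int_{T^{-1}(3D)}\bar f .
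\]
Thus $\mathbf x(\theta)$ satisfies \eqref{Eq:reg} with $\mu(A)=n^{-1}\sum_t|B_t(\theta')^{-1}|^r\int_{T_t(\theta')^{-1}A}\bar f$. By \textbf{(B.2)} and the ergodic theorem, the mass of $\mu$ is eventually bounded by a constant.

\textbf{(b) Tails.} Lemmas~\ref{Lem:grad} and~\ref{Lem:rec}, together with \eqref{Eq:iota}, show that eventually, on $V_n'$,
\[
\frac1n\sum_t|g_t|\mathbf 1\{|g_t|>M\}\le CM^{1-r_2}\qquad(1\le M\le M_n).
\]
So the left side of \eqref{Eq:heavy} is $O(t_0M_n+nM_n^{1-r_2})$, which is $o(n^{1/2-1/k})$ by \textbf{(B.4)} and \eqref{Eq:exp}. Summing over dyadic $M$ shows also that $n^{-1}\sum|g_t^\circ|^{r'}$ is bounded for every $r'<r_2$.

\textbf{(c) Limits.} Take any sequence $\theta_n\in V_n'$. The fitted log-densities $\phi^{(n)}$ converge to $\psi$ locally uniformly in the interior of its domain. Their supergradients therefore converge to $\nabla\psi(x)$ along any sequence tending to a point $x$ at which $\psi$ is differentiable (Rockafellar, 1970, Theorem~24.5). Such points have full $Q_0$-measure. Hence the empirical law of $(x_t,g_t,\iota_t)$ converges weakly to the law of $(\epsilon_t,\nabla\psi(\epsilon_t),\iota(\epsilon_t))$.

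The uniform integrability from (b) now gives \eqref{Eq:light}. With H\"older's inequality and \eqref{Eq:heavy}, it also lets us pass to the limit in the two identities of \eqref{Eq:gsum}. Fatou's lemma gives $Q_0(\iota-M)_+\le CM^{1-r_2}$, so $\iota\in L^{r_1}(Q_0)$.

Finally, by concavity along rays, the supremum defining $\psi_M(x)$ may be restricted to those $\lambda$ for which $x/\lambda$ is interior to the domain of $\psi$. So $\liminf\phi^{(n)}_M\ge\psi_M$, while $\limsup\phi^{(n)}\le\psi$. The last bound in \eqref{Eq:pop} follows from \eqref{Eq:steep}, Lemma~\ref{Lem:rec} and Fatou's lemma.
\end{proof}

By H\"older's inequality, $S_*[W]\in L^2(Q_0)$, so $H$ and $J$ are finite. We have $Q_0S_*[W]=0$ by \eqref{Eq:pop}, and $Q_0S_0[W]=0$ by integration by parts. The next lemma shows that the curvature under $Q_0$ is at least the Fisher information of the projection.

\begin{lem}[Curvature]
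\label{Lem:curv}
For every non-zero $W\in\mathfrak g$,
\[
Q_0(S_*[W]S_0[W])\ge\int S_*[W]^2e^\psi>0 .
\]
If $W=(\alpha,0)$, then also $\int S_*[W]^2e^\psi\ge Q_0(S_*[W]^2)$.
\end{lem}

\begin{proof}
Write $a=Q_0(S_*[W]S_0[W])$, and let $T_s\in\mathbb G$ be the flow of the vector field $x\mapsto Wx$. Let $M\to\infty$ through $\{4^jM_0\}$, and put $\sigma=1/M$ and $\gamma(s)=\E\psi_M(T_s\epsilon_t)$.

We have $\gamma'(s)=\int\nabla\psi_M(y)^TWy\,f_{T_s}(y)\,dy$. By \textbf{(B.1)} and $\E|\epsilon_t|^k<\infty$, the map $s\mapsto f_{T_s}$ is continuously differentiable in $L^1((1+|y|)dy)$, with derivative $-(S_0[W]\circ T_s^{-1})f_{T_s}$. Hence
\[
\gamma''(s)=-\E\big\{\nabla\psi_M(T_s\epsilon_t)^TW(T_s\epsilon_t)\,S_0[W](\epsilon_t)\big\}.
\]
Set $\iota=\infty$ outside the domain of $\psi$. Then $|\nabla\psi_M|\le C\min(M,1+\iota_+)$ almost everywhere. For $|s|\le\sigma$, \eqref{Eq:fT} gives $f_{T_s}\le C(f_0+M^{-r}\bar f)$, so $\nabla\psi_M(T_s\epsilon_t)$ is bounded in $L^{r_1}$. By H\"older's inequality, the integrand in $\gamma''$ is uniformly integrable. Also $\psi_M=\psi$ eventually on each compact subset of the interior of the domain. Therefore $\gamma''(s)\to-a$ uniformly in $|s|\le\sigma$.

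Put $\chi_\pm=\psi_M\circ T_{\pm\sigma}\pm\sigma\tr W-\psi$. Since $\psi_M\ge\psi$, Lemma~\ref{Lem:dss}(ii) gives
\[
-\sigma^2\{a+o(1)\}=\gamma(\sigma)+\gamma(-\sigma)-2\gamma(0)\le Q_0(\chi_++\chi_-)\le\int(\chi_++\chi_-)e^\psi .
\]
By a change of variables and \eqref{Eq:pop}, $\int e^{\chi_\pm}e^\psi\le\int e^{\psi_M}=1+o(\sigma^2)$. Thus
\[
\int\chi_\pm e^\psi\le o(\sigma^2)-\int(e^{\chi_\pm}-1-\chi_\pm)e^\psi .
\]
As $\chi_\pm/\sigma\to\pm S_*[W]$ almost everywhere on the domain, Fatou's lemma yields $a\ge\int S_*[W]^2e^\psi$.

Suppose that the last integral is zero. Then $\operatorname{div}(e^{\psi_M}Wx)$ vanishes almost everywhere on $\{\psi_M=\psi\}$. By \eqref{Eq:pop}, its $L^1$ norm on any bounded set is $O(M^{1-r_2})$. In the limit, $\operatorname{div}(e^\psi Wx)=0$ as a distribution, so the flow preserves the density $e^\psi$. By rigidity, $W=0$.

Finally let $W=(\alpha,0)$, and put $\chi(x)=\sup_{|s|\le1}\{\psi(x+s\alpha)-s^2/(2\sigma)\}-\psi(x)$. Almost everywhere on the domain, $0\le2\chi/\sigma\le(\alpha^T\nabla\psi)^2$, and $2\chi/\sigma$ tends to this upper bound as $\sigma\downarrow0$. The function $\psi+\chi$ is concave, so $Q_0\chi\le\int\chi e^\psi$. Fatou's lemma gives the last claim.
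\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Apply Lemma~\ref{Lem:curv} to $W=\sum h_jW^c_{tj}$, conditionally on $\mathcal F_{t-1}$. By \textbf{(B.3)}, $h^THh>0$ for $h\ne0$. The central limit theorem for stationary ergodic martingale differences gives $\Delta_n\stackrel{d}{\to}N(0,J)$. In the rest of the proof, unmarked sums, products and averages run over $t_0<t\le n$, and $N=n-t_0$.

\textbf{(a) Splitting the gradient.} Let $\Upsilon_n^\circ(\theta)=F(\mathbf x(\theta))+\sum_{t\le t_0}\tilde\ell_t+\sum\ell_t$. By \textbf{(A.4)} and Lemma~\ref{Lem:grad}(i), almost surely $\sup_{V_n}|\Upsilon_n-\Upsilon_n^\circ|\to0$, and $\Upsilon_n^\circ$ is eventually Lipschitz on $V_n$. So it suffices to prove \eqref{Eq:quad} for $\Upsilon_n^\circ$.

Let $\bar W_j$ be the average of the $W_{tj}(\theta)$. Differentiate $\Upsilon_n^\circ$ and subtract $\sum_{t\le n}(g_t^T\bar W_jx_t+\tr\bar W_j)$, which is zero by \eqref{Eq:gsum}. The traces with $t>t_0$ cancel. By \eqref{Eq:heavy} and $\max U_t=o(n^{1/k})$, we obtain, uniformly on $V_n'$,
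\[
\partial_j\Upsilon_n^\circ(\theta)=\sum\big\langle g_t^\circ(1,e_t^T),\,W_{tj}-\bar W_j\big\rangle+o(\sqrt n).
\]
Fix $\eta>0$ and a smooth, compactly supported $u$ with $\|\nabla\psi-u\|_{L^{r_1}(Q_0)}<\eta$. Put
\[
v(x)=u(x)(1,x^T),\qquad C_2=2(\E U_t^k)^{1/k},\qquad G_t=\frac{\{g_t^\circ-u(e_t)\}(1,e_t^T)}{C_2\eta}.
\]
Then $\nabla\Upsilon_n^\circ=A_n+C_2\eta R_n+o(\sqrt n)$, where
\[
A_{nj}(\theta)=\sum\langle v(e_t),W_{tj}-\bar W_j\rangle,\qquad R_{nj}(\theta)=\sum\langle G_t-\bar G,W_{tj}\rangle .
\]
The constants below do not depend on $\eta$ or $u$.

\textbf{(b) The smooth part.} By \textbf{(B.2)} and the uniform ergodic theorem, $n^{-1}\partial_iA_{nj}$ converges uniformly on $V$ to a continuous function. At $\theta_0$ the residual $\epsilon_t$ is independent of $W_t$ and $\partial W_t$, so the terms involving $\partial W_t$ cancel. Integration by parts shows that the limit at $\theta_0$ is
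\[
-\E\big\{u(\epsilon_t)^TW^c_{tj}\epsilon_t\;S_0[W^c_{ti}](\epsilon_t)\big\},
\]
which is within $C\eta$ of $-H_{ji}$. Furthermore, $n^{-1/2}A_{nj}(\theta_0)=\Delta^u_{nj}+o_P(1)$, where
\[
\Delta^u_{nj}=n^{-1/2}\sum_{t\le n}\langle v(\epsilon_t)-Q_0v,W^c_{tj}\rangle .
\]
By \eqref{Eq:pop}, $\Delta_n$ is the same expression with $\nabla\psi$ in place of $u$. Hence $\E|\Delta^u_n-\Delta_n|^2\le C\eta^2$. Uniformly in $|h|\le\sqrt n\delta_n$, we thus have
\begin{equation}
\label{Eq:smoothpart}
|n^{-1/2}A_n(\theta_0+h/\sqrt n)-\Delta_n+Hh|\le|\Delta_n^u-\Delta_n|+\{C\eta+o_P(1)\}(1+|h|).
\end{equation}

\textbf{(c) A change of measure.} Fix $\theta=\theta_0+h/\sqrt n\in V_n$. Put
\[
\delta=\frac{\max(1,|h|)}{\sqrt n},\qquad\pi=(1-\delta^2)f_0+\delta^2\bar f\Big/\!\int\bar f,\qquad Z_t=\frac{f_{T_t}(e_t)}{\pi(e_t)} .
\]
We claim that
\begin{equation}
\label{Eq:super}
\E\{Z_t\exp(-C\delta^2U_t^k)\mid\mathcal F_{t-1}\}\le1 .
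\end{equation}
Let $w_t=1+\sup_V|W_t|\le U_t$, which is $\mathcal F_{t-1}$-measurable.

Suppose first that $\delta w_t\le\delta^{2/r}$. Since $\partial_jT_t=W_{tj}\circ T_t$, Gronwall's inequality gives $|T_t-\id|\le C\delta w_t$. Then $f_{T_t}\le C\pi$ by \eqref{Eq:fT}, and
\[
\E(Z_t\mid\mathcal F_{t-1})=1+\int\frac{(f_{T_t}-\pi)^2}\pi\le1+C\int\big(\sqrt{f_{T_t}}-\sqrt\pi\big)^2\le1+C\delta^2w_t^2 .
\]

Otherwise $1/\delta\le U_t^{r/(r-2)}$. Recall that $f_0$ is bounded, that $|\log\det B_t|\le C\delta U_t$, and that $\pi(e_t)\ge c\delta^2U_t^{-d-1}$. As $k>2r/(r-2)$,
\[
\log Z_t\le C(\log U_t+\delta U_t)\le C\delta^2U_t^{2r/(r-2)}\log U_t\le C\delta^2U_t^k .
\]
This proves \eqref{Eq:super}.

Given $\mathcal F_{t_0}$, the innovations can be recovered recursively from the residuals at $\theta$. So $W_t$ is a measurable function of $e_{t_0+1},\dots,e_{t-1}$; we fix versions that are defined everywhere. Let $\P^\circ$ agree with $\P$ on $\mathcal F_{t_0}$ and make $e_{t_0+1},\dots,e_n$ conditionally i.i.d.\ with density $\pi$. With $Z=\prod Z_t$, the Cauchy--Schwarz inequality and \eqref{Eq:super} give, for any $A\in\mathcal F_n$,
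\begin{equation}
\label{Eq:change}
\P\Big(A,\ \sum U_t^k\le bN\Big)^2\le\E\Big(Z\,\mathbf 1\Big\{\sum U_t^k\le bN\Big\}\Big)\,\E(\mathbf 1_A/Z)\le e^{Cb(1+|h|^2)}\P^\circ(A).
\end{equation}

\textbf{(d) The fitted part.} Since $F$ is symmetric, the $G_t$ are permuted along with $e_{t_0+1},\dots,e_n$. So Lemma~\ref{Lem:perm} applies to each $R_{nj}(\theta)$ under $\P^\circ(\cdot\mid\mathcal F_{t_0})$, with $1/q=1/r_1+1/k$. Let $\mathcal E(\theta)$ be the intersection of the $m$ events $\mathcal E$ of that lemma with $\{\sum U_t^k\le bN\}$. By \eqref{Eq:change},
\[
\P\{\mathcal E(\theta),\ |R_n(\theta)|>x\sqrt n\}\le C\exp\{C_b(1+|h|^2)-c_bx^2\}.
\]
Consequently, for a suitable $C_b$, the variable
\[
Y(h)=\mathbf 1_{\mathcal E(\theta)}\big\{n^{-1/2}|R_n(\theta)|-C_b(1+|h|)\big\}_+
\]
has Gaussian tails, uniformly in $n$ and $h$. It follows that
\[
\Xi_n=\Big[\int_{|h|\le\sqrt n\delta_n}\Big\{\frac{Y(h)}{1+|h|}\Big\}^{m+1}dh\Big]^{1/(m+1)}\qquad\text{satisfies}\qquad\E\,\Xi_n^{m+1}\le C_b .
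\]

It remains to check that the events $\mathcal E(\theta)$ occur. Both $|(1,e_t^T)|$ and $|W_{tj}e_t|=|\partial_je_t|$ are at most $U_t$. By \eqref{Eq:light} and H\"older's inequality, eventually $\sum|G_t|^q\le N$ and $\sum\langle G_t,W_{tj}\rangle^2\le N$ throughout $V_n'$. The other sums in $\mathcal E(\theta)$ are bounded by $\sum(\omega_{t-t_0}U_t^2+U_t^k)$, whose mean is at most $CN$. So with probability at least $1-C/b-o(1)$, the event $\mathcal E(\theta)$ occurs for all $\theta\in V'_n$.

\textbf{(e) Integration.} Put $D(h)=n^{-1/2}\nabla\Upsilon_n^\circ(\theta_0+h/\sqrt n)-\Delta_n+Hh$. On the event just described, \eqref{Eq:smoothpart} and step (d) show that for all $1\le s\le\sqrt n\delta_n$,
\[
\frac1s\Big(s^{-m}\int_{|h|\le s}|D(h)|^{m+1}dh\Big)^{1/(m+1)}\le C_b\eta(1+\Xi_n)+C|\Delta_n^u-\Delta_n|+o_P(1).
\]
The left side does not depend on $b$ or $\eta$. Taking first $b$ large and then $\eta$ small, we conclude that it tends to zero in probability, uniformly in $s$.

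In particular, $Hh$ is an $L^1$ limit of gradients on the unit ball, so $H$ is symmetric. Hence $D$ is the gradient of the Lipschitz function
\[
\Upsilon^\circ_n(\theta_0+h/\sqrt n)-\Upsilon^\circ_n(\theta_0)-h^T\Delta_n+\tfrac12h^THh,
\]
which vanishes at $h=0$. By Morrey's inequality, its supremum norm on $\{|h|\le s\}$ is $o_P(1)s^2$, uniformly in $s$. This is \eqref{Eq:quad}.

By Theorem~\ref{Thm:cons}, we can choose $\delta_n$ so that $\P(\hat\theta_n\in V_n)\to1$. Let $\hat h=\sqrt n(\hat\theta_n-\theta_0)$. Comparing the values of $\Upsilon_n$ at $h=\hat h$ and $h=0$ in \eqref{Eq:quad} gives $\hat h=O_P(1)$. Comparing those at $\hat h$ and $H^{-1}\Delta_n$ then gives $\hat h=H^{-1}\Delta_n+o_P(1)$. The expansion of the likelihood ratio follows by substitution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:arma}]
Write $\Pi_\theta(z)=\sum_j\Pi_j(\theta)z^j$, so that $e_t(\theta)=\sum_j\Pi_j(\theta)X_{t-j}$ and $B_t=I$. By \textbf{(C.1)}, the $\Pi_j$ and their first two derivatives are $O(\varrho^j)$ uniformly on $\Theta$, for some $\varrho<1$. Since $\E|X_t|^k<\infty$, this gives \textbf{(A.2)}, \textbf{(A.4)} and \textbf{(B.2)}.

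Each $X_t$ has a conditional density given the past. A series $\sum_{j\ge1}D_jX_{t-j}$ can therefore be almost surely constant only if every $D_j$ is zero, as one sees from its first non-zero term. So \textbf{(C.2)} implies \textbf{(A.3)} and \textbf{(B.3)}.

(i) Lemma~\ref{Lem:curv} gives $H\succeq J$. By \eqref{Eq:pop},
\begin{equation}
\label{Eq:cr}
\E\nabla\psi(\epsilon_t)\nabla\psi(\epsilon_t)^T-\Gamma^{-1}=\operatorname{Cov}\{\nabla\psi(\epsilon_t)+\Gamma^{-1}\epsilon_t\}\succeq0,
\end{equation}
so $J\succeq V_G^{-1}$. Hence $H^{-1}JH^{-1}\preceq H^{-1}\preceq J^{-1}\preceq V_G$.

(ii) Equality forces $J=V_G^{-1}$. The matrix \eqref{Eq:cr} then annihilates the columns of $W_t^c$ almost surely, so it is zero. Thus $\nabla\psi(x)+\Gamma^{-1}x$ is constant on the open set $O=\{f_0>0\}$. For any smooth $\chi$ with compact support in $O$, both $\psi\pm t\chi$ are concave for small $t$. Lemma~\ref{Lem:dss}(ii) then gives $f_0=e^\psi$ on $O$, and hence almost everywhere, since both are densities. So $f_0$ is proportional to a Gaussian density restricted to a convex set. As $f_0$ is continuous, this set is $\R^d$.

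(iii) The limit law is that of $\sum_j\lambda_j\xi_j^2$, where the $\xi_j$ are independent standard normal and the $\lambda_j$ are the eigenvalues of $H^{-1}J$. By (i), these lie in $(0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:garch}]
\textbf{(a) Moments and initial values.} The bounds are of the kind used by Berkes, Horv\'ath and Kokoszka (2003) and Francq and Zako\"ian (2004). Let $\eta_t(\theta)=\sum_j\Pi_j(\theta)X_{t-j}$. Fix a coordinate and drop its index. Then
\[
\sigma_t^2(\theta)=\mathcal B(1)^{-1}+\sum_{j\ge1}\gamma_j\eta^2_{t-j}(\theta),\qquad\text{where}\quad\sum_j\gamma_jz^j=\mathcal A(z)/\mathcal B(z).
\]
Each $\gamma_j$ is a polynomial of degree at most $j$ in the GARCH parameters, with non-negative coefficients. So its derivatives of order $l\le2$ are bounded by $Cj^l\gamma_j$.

Take $\varrho<1$ close to one and put $\xi_t=1+\sum_{j\ge1}\varrho^j|X_{t-j}|$. Then $\gamma_j\le C\varrho^{3j}$, while $\eta_{t-j}(\theta)$ and its first two derivatives are bounded by $C\varrho^{-j}\xi_t$. With the Cauchy--Schwarz inequality, this gives
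\[
1\le\sigma_t\le C\xi_t,\qquad|\partial\sigma_t^2|\le C\sigma_t\xi_t,\qquad|\partial^2\sigma_t^2|\le C\xi_t^2 .
\]
By \textbf{(C.4)}, $\E\log\xi_t<\infty$, which gives \textbf{(A.2)} and $\xi_t=e^{o(t)}$ almost surely. The recursions for $\eta_t,\sigma_t^2$ and their derivatives forget initial values geometrically, up to factors $e^{o(t)}$. Hence \textbf{(A.4)} holds, together with its version for derivatives. We also obtain
\[
|W_t|+|B_t^{-1}|\le C\xi_t,\qquad|\partial W_t|\le C\xi_t^2,\qquad|e_t|+|\partial e_t|\le C\xi_t\xi_{t+1},
\]
which proves \textbf{(B.2)} in case (ii).

In case (i), split the series at $N_t=C(1+\log\xi_t)$, with $C$ so large that $\sum_{j>N_t}j^2\gamma_j\eta_{t-j}^2\le1$ on $\Theta$. This gives $|W_t|\le CN_t$ and $|\partial W_t|\le CN_t^2$. For any $s>0$, we have $|\log\{\gamma_j(\theta)/\gamma_j(\theta_0)\}|\le sj$ on a small enough ball $V$, and then $|B_t|+|B_t^{-1}|\le Ce^{sN_t}$. For small $s$, all these bounds have the required moments by \textbf{(C.4)}. They are independent of $\epsilon_t$, and $e_t=B_t\epsilon_t$, so \textbf{(B.2)} follows.

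\textbf{(b) Identifiability.} Suppose that $T_t(\theta)$ is almost surely fixed. In each coordinate there are then constants $c_1,c_2$ with
\[
\eta_t(\theta)-\eta_t(\theta_0)=c_1\sigma_t(\theta_0),\qquad\sigma_t^2(\theta)=c_2\sigma_t^2(\theta_0).
\]
Given $\mathcal F_{t-2}$, the left side of the first equation is affine in $\epsilon_{t-1}$, whereas $\sigma_t(\theta_0)$ is strictly convex in one coordinate of $\epsilon_{t-1}$. Since $Q_0$ has a density, $c_1=0$. The ARMA parameters therefore agree, as in the preceding proof.

The second equation now gives $\mathcal A/\mathcal B=c_2\mathcal A_0/\mathcal B_0$ and $\mathcal B(1)^{-1}=c_2\mathcal B_0(1)^{-1}$, where the subscript $0$ refers to $\theta_0$. By \textbf{(C.3)}, $\mathcal B_0$ divides $\mathcal B$, so $\mathcal B=\mathcal B_0$. Then $c_2=1$ and $\mathcal A=\mathcal A_0$. This proves \textbf{(A.3)}.

For \textbf{(B.3)}, let a dot denote the derivative at $\theta_0$ in the direction $h$. If $\sum h_jW^c_{tj}=0$, then $\dot\eta_t=c_1\sigma_t$ and $2\dot\sigma_t=c_2\sigma_t$. As before, $c_1=0$ and the ARMA part of $h$ vanishes. We are left with
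\[
(\dot{\mathcal A}-c_2\mathcal A_0)\mathcal B_0=\mathcal A_0\dot{\mathcal B},\qquad\dot{\mathcal B}(1)=-c_2\mathcal B_0(1).
\]
So $\mathcal B_0$ divides $\dot{\mathcal B}$, which has degree at most $q'$ and vanishes at zero. Thus $\dot{\mathcal B}=0$, $c_2=0$ and $\dot{\mathcal A}=0$, that is, $h=0$.
\end{proof}

\section*{References}
{\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{2pt}

Bercu, B. and Touati, A. (2008). Exponential inequalities for self-normalized martingales with applications. \emph{Ann. Appl. Probab.} 18, 1848--1869.

Berkes, I., Horv\'ath, L. and Kokoszka, P. (2003). GARCH processes: structure and estimation. \emph{Bernoulli} 9, 201--227.

Bollerslev, T. (1990). Modelling the coherence in short-run nominal exchange rates: a multivariate generalized ARCH model. \emph{Rev. Econ. Statist.} 72, 498--505.

Chen, Y. (2015). Semiparametric time series models with log-concave innovations: maximum likelihood estimation and its consistency. \emph{Scand. J. Statist.} 42, 1--31. arXiv:1111.6291.

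Chernoff, H. and Savage, I. R. (1958). Asymptotic normality and efficiency of certain nonparametric test statistics. \emph{Ann. Math. Statist.} 29, 972--994.

Drost, F. C., Klaassen, C. A. J. and Werker, B. J. M. (1997). Adaptive estimation in time-series models. \emph{Ann. Statist.} 25, 786--817.

D\"umbgen, L., Samworth, R. and Schuhmacher, D. (2011). Approximation by log-concave distributions, with applications to regression. \emph{Ann. Statist.} 39, 702--730.

Dunsmuir, W. and Hannan, E. J. (1976). Vector linear time series models. \emph{Adv. Appl. Probab.} 8, 339--364.

Feng, O. Y., Kao, Y.-C., Xu, M. and Samworth, R. J. (2024). Optimal convex $M$-estimation via score matching. arXiv:2403.16688.

Francq, C. and Zako\"ian, J.-M. (2004). Maximum likelihood estimation of pure GARCH and ARMA-GARCH processes. \emph{Bernoulli} 10, 605--637.

Hafner, C. M. and Rombouts, J. V. K. (2007). Semiparametric multivariate volatility models. \emph{Econometric Theory} 23, 251--280.

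Hallin, M. (1994). On the Pitman non-admissibility of correlogram-based methods. \emph{J. Time Ser. Anal.} 15, 607--611.

Hallin, M., La Vecchia, D. and Liu, H. (2022). Center-outward R-estimation for semiparametric VARMA models. \emph{J. Amer. Statist. Assoc.} 117, 925--938.

Hallin, M. and Werker, B. J. M. (2003). Semi-parametric efficiency, distribution-freeness and invariance. \emph{Bernoulli} 9, 137--165.

Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.} 44, 2756--2779.

Kreiss, J.-P. (1987). On adaptive estimation in stationary ARMA processes. \emph{Ann. Statist.} 15, 112--133.

Laha, N. (2021). Adaptive estimation in symmetric location model under log-concavity constraint. arXiv:2105.04287.

Lee, A., Stoltenberg, E. A. and Mykland, P. A. (2025). Semiparametrics via parametrics and contiguity. arXiv:2501.09483.

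Murphy, S. A. and van der Vaart, A. W. (2000). On profile likelihood. \emph{J. Amer. Statist. Assoc.} 95, 449--465.

Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton University Press.

Serfling, R. J. (1974). Probability inequalities for the sum in sampling without replacement. \emph{Ann. Statist.} 2, 39--48.
\par}

\end{document}
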